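\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\V{{\mathbf V}}
\def\cO{{\mathcal O}}
\def\cD{{\mathcal D}}
\def\cM{{\mathcal M}}
\def\cU{{\mathcal U}}
\def\cC{{\mathcal C}}
\def\fp{{\mathfrak p}}
\def\fb{{\mathfrak b}}
\def\fc{{\mathfrak c}}
\def\fm{{\mathfrak m}}
\def\la{\lambda}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Pf}{Pf}

\begin{document}

\title{Bideterminants and the noetherian problem for $GL$-algebras}
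\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that at characteristic 0 every twisted commutative algebra
which is finitely generated in degrees at most 2 is noetherian. Over an
infinite field of characteristic $p>0$, we find all polynomial
representations $P$ of finite length for which the $GL$-stable ideals of
$\Sym(P)$ satisfy the ascending chain condition. They are those whose
composition factors are trivial or Frobenius twists of the natural module.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be an infinite field, let $\V$ be the $K$-space with basis
$e_1,e_2,\ldots$, and let $GL$ be the union of the groups $GL(n,K)$.
A {\em $GL$-algebra} is a commutative $K$-algebra with a polynomial action
of $GL$; at characteristic 0 this is the same thing as a twisted
commutative algebra. It is {\em noetherian} if submodules of finitely
generated modules are finitely generated, everything being taken
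equivariantly. A central problem of representation stability is to decide
which finitely generated $GL$-algebras are noetherian.

At characteristic 0, Snowden [S1] settled the case of generators of degree
1. Nagpal-Sam-Snowden [NSS] treated a single generic symmetric,
skew-symmetric or rectangular matrix, and Sam-Snowden [SS] a single
symmetric or skew-symmetric form together with one linear form. For
several forms, Eggermont [E] proved the chain condition on closed sets, and
Draisma [Dr] extended this to all degrees and characteristics. These
topological results do not bound the equations of a variety, or their
syzygies. At characteristic 2, Ganapathy [Gan], building on work of
Draisma, Krasilnikov and Krone, found an infinite ascending chain of ideals
in $\Sym(\bigwedge^2\V)$.

We show that at characteristic 0, {\em every $GL$-algebra which is finitely
generated in degrees at most 2 is noetherian} (Theorem \ref{zero}). At
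characteristic $p>0$ we treat all degrees: {\em for $P$ of finite length,
the ideals of $\Sym(P)$ satisfy the ascending chain condition if and only
if each composition factor of $P$ is trivial or a Frobenius twist of $\V$}
(Theorem \ref{charp}). To our knowledge, the first question was open
already for two quadratic forms, and no non-noetherian example was known at
odd characteristic. We do not settle the case of generators of degree 3 or
more at characteristic 0.

The method has some resemblance to Cliff's straightening of bideterminants on the
orthogonal group [Cl]. There the coordinate ring is filtered by shape.
Contraction with the bilinear form deletes boxes in pairs, so that
relations simplify modulo terms of smaller size, and one can argue by
induction on size. Something similar happens with the relations of an arbitrary
module. After contraction with suitable auxiliary forms, and modulo
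generators of smaller size, the relations no longer involve the generic
forms at all (Section 4). On the locus where some combination of the forms
has bounded rank, the bideterminants of large shape vanish, and we use
induction on the number of forms (Section 5).

A second step in [Cl] is to divide an identity of bideterminants by a
factorial, and only then pass to characteristic $p$. In Section 7 we divide
the bideterminant with $p$ equal columns by $p!$. Modulo $p$ the result is
outside the span of the bideterminants with at most $p$ columns, while all
its derivatives are inside. This gives the infinite chains.

Several ideas are borrowed. The plan of proving noetherianity by way
of finiteness of Tor and the quotient by torsion modules is from [NSS].
Section 4 is parallel to the shift argument for FI-modules in [CEFN]. The
use of superspaces to detect ideals is due to Snowden [S2]. For $p=2$, the
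divided squares of Pfaffians in Section 7 are dual to the cycles used in
[Gan].

\section{Preliminaries}

A {\em polynomial representation} is a subquotient of a direct sum of
tensor powers of $\V$. It is graded by degree, and may be regarded as a
functor of $\V$. All ideals and modules over a $GL$-algebra are understood
to carry a compatible polynomial action. {\em Finitely generated} means
generated by a subrepresentation of finite length.

Until Section 6 we take $K=\C$. A polynomial representation $F$ is then a
direct sum of Schur functors $S_\la$. It can be evaluated on a
finite-dimensional superspace $V$, and $F\mapsto F(V)$ is exact and
preserves tensor products. If $\cO$ is a supercommutative algebra, an even
$\cO$-linear map $V\otimes\cO\to V'\otimes\cO$ induces a map
$F(V)\otimes\cO\to F(V')\otimes\cO$, naturally in $F$. By [BR],
\begin{equation}\label{hook}
S_\la(\C^{a|b})\ne0\quad\mbox{if and only if}\quad\la_{a+1}\le b.
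\end{equation}
We call $F$ {\em hook-bounded} if there is an $n$ such that
$\la_{n+1}\le n$ for all $S_\la$ occurring in $F$. In that case a
subquotient of $F$ which vanishes on $\C^{n|n}$ is 0. By Pieri's rule these
$S_\la$ are the constituents of
$\Sym(\V)^{\otimes n}\otimes\bigwedge(\V)^{\otimes n}$, so a tensor product
of hook-bounded representations is hook-bounded.

The filtration of $\Sym(V\otimes W)$ by the shape of bideterminants splits
over $\C$, giving
$$\Sym(V\otimes W)=\bigoplus_\la S_\la V\otimes S_\la W.$$
By [DEP], the ideal generated by the summand of shape $\nu$ is the sum of
those of shape $\la\supseteq\nu$.

Suppose that $A$ is a $GL$-algebra, $W$ is a polynomial representation, and
$\beta:\V\otimes W\to A$ is equivariant. Let $I_\la(\beta)$ be the ideal
generated by the image in $A$ of $S_\la\V\otimes S_\la W$. A homomorphism
$A(V)\to\cO$ turns $\beta$ into a linear map
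$\phi:V\otimes\cO\to W(V)^*\otimes\cO$, and sends the generators of
$I_\la(\beta)(V)$ to the matrix entries of $S_\la(\phi)$.

\begin{lemma}\label{square}
Suppose that $W=\V$ and $I_\nu(\beta)=0$, where $\nu$ is the $n\times n$
square. Then the subalgebra generated by the image of $\beta$ is
hook-bounded.
\end{lemma}
\begin{proof}
It is a quotient of the sum of the $S_\la\V\otimes S_\la\V$ with
$\la_n<n$.
\end{proof}

Let $A$ be finitely generated. Then $A(V)$ is a finitely generated
supercommutative algebra, finite over its noetherian even part. A
{\em point} of $A(V)$ is a homomorphism $A(V)\to\C$. An ideal $I$
{\em vanishes} at the point if $I(V)$ maps to 0.

An ideal $\fp\ne A$ is {\em prime} if $IJ\subseteq\fp$ implies
$I\subseteq\fp$ or $J\subseteq\fp$, for $GL$-stable ideals $I,J$. We call
$A$ a {\em domain} if 0 is prime; a domain may have nilpotent elements. Let
$\rad I$ be the sum of the ideals having a power contained in $I$.

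\begin{theorem}[{[S2], [Dr]}]\label{points}
Let $A$ be finitely generated. (i) An ideal $J$ lies in $\rad I$ if and
only if it vanishes at all points of $(A/I)(V)$, for all superspaces $V$.
(ii) The ideals $\rad I$ satisfy the ascending chain condition.
\end{theorem}

Part (ii) follows from (i) and Draisma's theorem that the closed stable
subsets of the spectrum of a finitely generated $GL$-algebra satisfy the
descending chain condition. One applies it to the reduced ring of
$A(\V\otimes\C^{1|1})$.

\section{Koszul Homology and Torsion}

In this section and the next two,
\begin{equation}\label{A}
A=C\otimes S,\qquad S=\Sym(P),\qquad P=P_1\oplus\cdots\oplus P_r,
\end{equation}
where $C$ is a finitely generated hook-bounded $GL$-algebra and each $P_i$
is $\Sym^2\V$ or $\bigwedge^2\V$. Let $q_i:\V\otimes\V\to P_i$ be the
natural map. At a point of $A(V)$ it becomes an even bilinear form on $V$,
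symmetric or skew in the super sense.

\begin{lemma}\label{C}
A hook-bounded $C$-module $N$ is finitely generated if $N(V)$ is finitely
generated over $C(V)$ for all $V$. The algebra $C$ is noetherian.
\end{lemma}
\begin{proof}
Let $V=\C^{n|n}$, where $n$ is a bound for $N$. Choose $F\subseteq N$ of
finite length such that $F(V)$ generates $N(V)$. Then $N/CF$ vanishes on
$V$, so it is 0. A finitely generated $C$-module is hook-bounded, and the
rings $C(V)$ are noetherian, so the first statement applies to its
submodules.
\end{proof}

For an $A$-module $M$, or a bounded complex of them, the $C$-modules
$\Tor_i^S(M,\C)$ are the homology of the Koszul complex
$\bigwedge^\bullet P\otimes M$. Adapting the terminology of [NSS], we say
that $M$ is {\em FT} if all of them are finitely generated.

\begin{lemma}\label{FT}
(i) If two terms of a short exact sequence are FT, so is the third. A
direct summand of an FT module is FT.
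(ii) An FT module is finitely generated.
(iii) If $M$ is finitely generated and $M/M'$ is FT, then $M'$ is finitely
generated.
(iv) If $N$ is a finitely generated $C$-module, then $N\otimes S$ is FT.
\end{lemma}
\begin{proof}
Since $P$ has positive degree, Nakayama's lemma shows that $M$ is finitely
generated if and only if $\Tor_0^S(M,\C)$ is. Now (i), (ii) and (iii)
follow from the long exact sequence and Lemma \ref{C}. In (iv), $\Tor_0$ is
$N$ and the other groups vanish.
\end{proof}

So to prove that $A$ is noetherian, it is enough to prove that all finitely
generated modules are FT.

Let $D=A/\fp$ be a domain. A $D$-module is {\em torsion} if each finitely
generated submodule is killed by a non-zero ideal of $D$. Torsion modules
are closed under subquotients, extensions and direct sums.

\begin{lemma}\label{ann}
Let $F$ be an irreducible subrepresentation of a $D$-module $M$. Let $V_0$
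be an even subspace of a superspace $V$, and let $0\ne m\in F(V_0)$. If
$am=0$ for some even, non-nilpotent $a\in D(V)$, then $DF$ is torsion.
\end{lemma}
\begin{proof}
Let $d$ be the degree of $F$, and let $V'$ be a copy of $V_0$. Let $X$ be
an even endomorphism of $V\oplus V'$ which maps $V_0$ isomorphically to
$V'$, and kills $V'$ and a complement of $V_0$ in $V$. Applying $1+tX$ to
$am=0$ gives
$$(a+a_1t+\cdots)(m+m_1t+\cdots+m_dt^d)=0,\qquad 0\ne m_d\in F(V').$$
By induction $a^{j+1}m_j=0$. So $a^{d+1}\otimes m_d$ is a non-zero element
of the kernel of
$$D(V)\otimes F(V')\to M(V\oplus V').$$
This kernel is a polynomial functor in the two variables $V,V'$. As $F$ is
irreducible, it equals $G(V)\otimes F(V')$ for a non-zero subrepresentation
$G$ of $D$. Composing with the sum map $\V\oplus\V\to\V$ gives $GF=0$.
\end{proof}

Our induction will provide the following hypothesis on $D$:
\begin{equation}\label{hyp}
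\mbox{every finitely generated torsion $D$-module is FT.}
\end{equation}

\begin{lemma}\label{compare}
Assume (\ref{hyp}). Let $M\to M'$ be a map of $D$-modules with torsion
kernel, where $M$ is finitely generated. If $M'$ and the cokernel are FT,
then $M$ is FT.
\end{lemma}
\begin{proof}
The image is FT. By Lemma \ref{FT}(iii) the kernel is finitely generated,
so it is FT by (\ref{hyp}).
\end{proof}

\section{Main Technical Result}

We begin with the algebra $C$. It is generated over its degree 0 part by
the images of finitely many maps $y_j:\V^{\otimes d_j}\to C$ with
$d_j\ge1$. We take this list to be closed under permuting the arguments,
and assemble it into a map
$$y:\V\otimes W\to C,\qquad W=\bigoplus_j\V^{\otimes(d_j-1)}.$$
The {\em null space} of a homomorphism $C(V)\to\cO$ is the kernel of the
resulting map $\phi:V\otimes\cO\to W(V)^*\otimes\cO$. Each $y_j$ becomes 0
as soon as one of its arguments lies in the null space.

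\begin{lemma}\label{null}
If $C\ne0$, there are an integer $c$ and a non-zero ideal $\fc$ of $C$ such
that the following hold.
(i) At each point of $C(V)$ the null space has codimension at most $c$.
(ii) Let $\cO$ be local with residue field $\C$, and let $C(V)\to\cO$
reduce to a point $x$ where $\fc$ does not vanish. Then the null space is a
free direct summand of $V\otimes\cO$, which reduces to the null space at
$x$.
\end{lemma}
\begin{proof}
The shape of every constituent of $S_\la\V\otimes S_\la W$ contains $\la$.
Since $C$ is hook-bounded, $I_\la(y)=0$ for some $\la$. Choose such a $\la$
of least size $c$. Remove a box to get a partition $\mu$, and let
$\fc=I_\mu(y)$.

If $\phi$ has rank $a|b$ at a point, then $S_\la(\C^{a|b})=0$, and
(\ref{hook}) gives $a+b<c$. In (ii), row and column operations put $\phi$
in the form $1\oplus\phi'$, where $1$ is the identity of $\cO^{a|b}$ and
$\phi'$ has entries in the maximal ideal. As $\fc$ does not vanish at $x$,
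we have $S_\mu(\C^{a|b})\ne0$. But $S_\mu(1)\otimes\phi'$ is a direct
summand of $S_\la(\phi)=0$. Hence $\phi'=0$.
\end{proof}

Now let $U$ be an even space with forms $b_1,\ldots,b_r$, where $b_i$ has
the same symmetry as $q_i$. Define a homomorphism
$$\rho:A(V\oplus U)\to A(V)$$
as follows. On $C(V\oplus U)$ it is induced by the projection to $V$. For
$v,v'\in V$ and $u,u'\in U$ it sends
$$q_i(v,v')\mapsto q_i(v,v'),\qquad q_i(u,v)\mapsto0,\qquad
q_i(u,u')\mapsto b_i(u,u').$$
Its kernel is generated by the $q_i(u,v)$, the $q_i(u,u')-b_i(u,u')$, and
the values of the $y_j$ having an argument in $U$. For an $A$-module $M$
put
$$(\Sigma M)(V)=M(V\oplus U)/(\ker\rho)M(V\oplus U).$$
This is natural in $V$, so $\Sigma M$ is an $A$-module. The inclusion of
$V$ in $V\oplus U$ gives a homomorphism $M\to\Sigma M$.

\begin{example}
Let $C=\C$, let $q$ be a single symmetric form, and let $M$ be the ideal
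generated by $P$. Write $[v\,v']$ for the generator $q(v,v')$ of $M$. Take
$U=\C u$ with $b(u,u)=1$. The relation $q(u,u)[v\,v']=q(v,v')[u\,u]$ becomes
$$[v\,v']=q(v,v')[u\,u]$$
in $\Sigma M$. The generator $[u\,u]$ has degree 0 in $V$, so a pair of
boxes has been deleted. Modulo this smaller generator the relation reads
$[v\,v']=0$, and $q$ has disappeared from it.
\end{example}

The same thing can be arranged for every module.

\begin{lemma}\label{main}
Let $M$ be generated by a representation $F$ of finite length, homogeneous
of degree $d$. For a suitable choice of $U$ and the $b_i$, there is a
submodule $M_1$ of $\Sigma M$, finitely generated in degrees less than $d$,
such that $M$ maps onto $\Sigma M/M_1$ and
$$\Sigma M/M_1\cong N\otimes S$$
for a finitely generated $C$-module $N$.
\end{lemma}
\begin{proof}
Write $M=(F\otimes C\otimes S)/R$. An element $f$ of $R$ is a polynomial
function $f(q)$ of an $r$-tuple of forms, with values in $F\otimes C$. Let
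$R_0$ be the span of all the values of all $f\in R$. This is a $GL$-stable
$C$-submodule of $F\otimes C$, and $R\subseteq R_0\otimes S$. By Lemma
\ref{C}, $R_0$ is generated by the values of finitely many elements of $R$.
They lie in $R(V_0)$ for some finite-dimensional $V_0\subset\V$.

Let $U$ be the sum of $V_0$ and $r$ copies of $V_0^*$. Let $b_i$ pair the
$i$-th copy of $V_0^*$ with $V_0$, extended by symmetry or skew-symmetry,
and let it be 0 otherwise. Any $r$-tuple $\beta$ of forms on $V_0$, of the
given symmetries, is the pullback of $(b_i)$ along
$$\theta:V_0\to U,\qquad
\theta(v)=\bigl(v,\tfrac12\beta_1(v,\cdot),\ldots,
\tfrac12\beta_r(v,\cdot)\bigr).$$

We have $F(V\oplus U)=F(V)\oplus F'(V)$, where $F'$ is the kernel of the
projection. It has finite length and degrees less than $d$. The module
$\Sigma M$ is a quotient of $(F\oplus F')\otimes A$; let $M_1$ be the image
of $F'\otimes A$. Then $\Sigma M/M_1=(F\otimes A)/R'$, where $R'(V)$ is the
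image of $R(V\oplus U)$ under the projection on $F$ and the map $\rho$ on
$A$. In particular $M$ maps onto this quotient. From
$R\subseteq R_0\otimes S$ we get $R'\subseteq R_0\otimes S$.

For the reverse inclusion, take $f\in R(V_0)$, and apply to it the linear
map $(1,\theta):V_0\to V_0\oplus U$. The image of the result in $R'(V_0)$
is the function $f(q+\beta)$. As $\beta$ is arbitrary, $R'(V_0)$ contains
all the partial derivatives of $f$. Being an $S(V_0)$-module, it then
contains each value
$$f(\beta)=\sum_\alpha\frac{(\beta-q)^\alpha}{\alpha!}\,
\partial^\alpha f(q).$$
So $R'$ contains generators of $R_0$. Hence $R'=R_0\otimes S$, and we take
$N=(F\otimes C)/R_0$.
\end{proof}

Next we show that only torsion is lost in passing to $\Sigma M$.

\begin{lemma}\label{kernel}
If $A$ is a domain and $M$ is finitely generated, then the kernel of
$M\to\Sigma M$ is torsion.
\end{lemma}
\begin{proof}
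Let $F$ be an irreducible subrepresentation of the kernel, and take
$0\ne m\in F(V_0)$ with $V_0$ even. By Theorem \ref{points}(i) there is a
point of some $C(V_1)$ at which $\fc$ does not vanish. Put
$$V=V_0\oplus U\oplus Z\oplus V_1,\qquad Z=Z_1\oplus\cdots\oplus Z_r,
\qquad Z_i=(V_0\oplus U)^*.$$
We define a point $x$ of $A(V)$. On $C(V)$ it comes from the given point by
the projection $V\to V_1$. The form $q_i$ is $b_i$ on $U$, pairs $Z_i$ with
$V_0\oplus U$ with the required symmetry, and is 0 otherwise. Then $\fc$
does not vanish at $x$, and the null space at $x$ contains $U\oplus Z$.

Let $\fm$ be the kernel of $x$, and let $\cO=A(V)/\fm^k$ for some $k\ge1$.
By Lemma \ref{null}(ii), a basis of $U\oplus Z$ lifts to even vectors in
the null space of $C(V)\to\cO$. Let $L$ be their span. We look for an even
map $\theta:U\otimes\cO\to L$ such that
\begin{equation}\label{solve}
q_i(\theta u,v)=0,\qquad q_i(\theta u,\theta u')=b_i(u,u')
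\end{equation}
for all $i$, all $u,u'\in U$ and all $v\in V_0$. These are polynomial
equations over the even part of $\cO$, which is an artinian local ring.

Modulo $\fm$, the inclusion of $U$ is a solution. Change it by a map
$\delta=(\delta_i):U\to Z$. The left sides of (\ref{solve}) change by
$$\delta_i(u)(v)\qquad\mbox{and}\qquad
\delta_i(u)(u')\pm\delta_i(u')(u).$$
In this way we get, independently for each $i$, any pairing of $U$ with
$V_0$ and any form on $U$ of the symmetry of $q_i$. So the Jacobian is
surjective, and $\theta$ exists by Hensel's lemma.

The inclusion of $V_0$, together with $\theta$, gives a map
$(V_0\oplus U)\otimes\cO\to V\otimes\cO$. This induces a ring homomorphism
$A(V_0\oplus U)\to\cO$ and a compatible map
$$M(V_0\oplus U)\to M(V)\otimes_{A(V)}\cO=M(V)/\fm^kM(V),$$
which is the natural one on $M(V_0)$. The ring homomorphism kills
$\ker\rho$, by (\ref{solve}) and the choice of $L$. So the second map
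factors through $(\Sigma M)(V_0)$, where $m$ is 0.

Thus $m\in\fm^kM(V)$ for all $k$. The odd elements generate a nilpotent
ideal, so Krull's intersection theorem applies over the even part of
$A(V)$. It gives an even $a$ with $a(x)=1$ and $am=0$. Now use Lemma
\ref{ann}.
\end{proof}

\begin{prop}\label{generic}
If $A$ is a domain satisfying (\ref{hyp}), then every finitely generated
$A$-module is FT.
\end{prop}
\begin{proof}
Use induction on the largest degree $d$ of a generator of $M$. By Lemma
\ref{FT}(i) we may factor out the generators of smaller degree. Choose
$\Sigma$ by Lemma \ref{main}. The module $M_1$ is FT by induction; it is 0
if $d=0$. So $\Sigma M$ is FT, by Lemma \ref{FT}(iv). The cokernel of
$M\to\Sigma M$ is a quotient of $M_1$, and so it too is FT by induction.
Lemmas \ref{kernel} and \ref{compare} finish the proof.
\end{proof}

\section{Forms of Bounded Rank}

In this section $\fp$ is a non-zero prime of $A$ with $\fp\cap C=0$, and
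$D=A/\fp$. By a {\em combination} we mean a sum $\sum z_iq_i$ taken over
the forms of one symmetry type, with coefficients not all 0.

\begin{lemma}\label{rank}
There are an integer $n$ and a non-zero ideal $\fb$ of $C$ such that at
each point of $D(V)$ where $\fb$ does not vanish, some combination has rank
less than $n$.
\end{lemma}
\begin{proof}
Choose a non-zero $f\in\fp$ of weight $(1^\ell)$, and regard it as a
natural multilinear function $f(v_1,\ldots,v_\ell)$. Write
$f=\sum_\pi f_\pi$, where $\pi$ runs over the partial matchings of
$\{1,\ldots,\ell\}$, and $f_\pi$ collects the terms in which the $q_i$ are
applied to exactly the pairs of $\pi$. Among the $\pi$ with $f_\pi\ne0$,
choose one with the largest number $k$ of pairs. After renumbering,
$$f_\pi=\sum_{i_1,\ldots,i_k}q_{i_1}(v_1,v_2)\cdots
q_{i_k}(v_{2k-1},v_{2k})\,g_{i_1\ldots i_k}(v_{2k+1},\ldots,v_\ell),$$
with the $g$'s in $C$. Let $\fb$ be the ideal they generate, and take
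$n>2(c+r\ell)$, with $c$ as in Lemma \ref{null}.

Suppose that $\fb$ does not vanish at a point $x$ of $D(V)$, and that all
combinations have rank at least $n$ there. Choose homogeneous vectors
$v_{2k+1},\ldots,v_\ell$ for which the tensor
$g=(g_{i_1\ldots i_k})\in(\C^r)^{\otimes k}$ is non-zero at $x$. For
$t=1,\ldots,k$ in turn, we choose homogeneous $v_{2t-1},v_{2t}$ such that
\begin{enumerate}
\item both lie in the null space at $x$, and are orthogonal under every
$q_i$ to all vectors chosen at earlier steps;
\item the tensor $g$, already contracted in its first $t-1$ places, stays
non-zero when contracted in place $t$ with $(q_i(v_{2t-1},v_{2t}))_i$.
\end{enumerate}
To see that this is possible, note that (1) defines a graded subspace of
codimension at most $c+r\ell$. No combination vanishes identically on it.
Separating symmetric and skew parts, we see that the restrictions of
$q_1,\ldots,q_r$ to it are linearly independent. So the vectors
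$(q_i(v,v'))_i$ span $\C^r$, and (2) can be met.

Evaluate $f$ on these vectors. By (1), $f_{\pi'}$ gives 0 unless $\pi'$
contains all the pairs of $\pi$, and then $\pi'=\pi$ by the choice of $k$.
By (2), $f_\pi$ does not give 0. So $f$ does not vanish at $x$, contrary to
$f\in\fp$.
\end{proof}

Fix a symmetry type. Introduce a variable $z_i$, fixed by $GL$, for each
form of that type, and put
$$q_z=\sum z_iq_i,\qquad B=A[z]/I_\nu(q_z),$$
where $\nu$ is the $n\times n$ square. For a module $N$ graded by degree in
$z$, and a non-empty set $\sigma$ of indices, let $N_\sigma$ be the part of
$z$-degree 0 in $N[z_i^{-1}:i\in\sigma]$.

\begin{lemma}\label{charts}
(i) Each $B_\sigma$ is an algebra of the form (\ref{A}), with $r-1$ in
place of $r$.
(ii) For one of the two symmetry types and some $i$, the map
$D\to D\otimes_AB_{\{i\}}$ is injective.
\end{lemma}
\begin{proof}
(i) Take $i\in\sigma$, and use $q_z/z_i$ in place of $q_i$ as a generator.
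Then
$$B_\sigma\cong\bigl(C\otimes\C[z]_\sigma\otimes
\Sym(P_i)/I_\nu(q_i)\bigr)\otimes\Sym\Bigl(\bigoplus_{j\ne i}P_j\Bigr).$$
The first factor is hook-bounded, by Lemma \ref{square}.

(ii) For $1\le i\le r$ let $J_i$ be the kernel of this map, formed with the
symmetry type of $q_i$. If a combination with $z_i=1$ has rank less than
$n$ at a point of $D(V)$, then by (\ref{hook}) the point extends to
$(D\otimes_AB_{\{i\}})(V)$. So $J_i$ vanishes there. By Lemma \ref{rank},
$\fb J_1\cdots J_r$ vanishes at all points. Since $D$ is a domain, Theorem
\ref{points}(i) shows that this product is 0. As $\fb D\ne0$, some $J_i$ is
0.
\end{proof}

\begin{prop}\label{special}
Suppose that $D$ satisfies (\ref{hyp}), and that all algebras (\ref{A})
with $r-1$ forms are noetherian. Then every finitely generated $D$-module
$M$ is FT.
\end{prop}
\begin{proof}
Use the symmetry type given by Lemma \ref{charts}(ii). We will construct a
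bounded FT complex which agrees, up to torsion, with a sum of copies of
$M$.

Let $T$ be the functor from $D$-modules to the quotient category by torsion
modules [Gab]. It is exact and commutes with direct limits. The object
$T(D)$ is simple, so $\F=\End T(D)$ is a division ring. Any two of its
elements are represented by maps $\alpha,\beta:I\to D$ from a non-zero
ideal. For $a,b\in I$ we have
$\alpha\beta(ab)=\alpha(a)\beta(b)=\beta\alpha(ab)$, so $\F$ is a field.

The subobjects of $T(D[z])=T(D)\otimes_\F\F[z]$ correspond to the
$\F$-subspaces of $\F[z]$. Hence
$$T(D\otimes_AB)=T(D)\otimes_\F\F[z]/\mathfrak a$$
for a homogeneous ideal $\mathfrak a$. By Lemma \ref{charts}(ii), the
projective scheme defined by $\mathfrak a$ is not empty. Let
$\mathfrak n\supseteq\mathfrak a$ be the homogeneous ideal of a closed
point, of degree $e$ over $\F$. Let $J$ be the largest $D$-submodule of
$D[z]$ with $T(J)=T(D)\otimes_\F\mathfrak n$. It is a homogeneous ideal,
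and $E=D[z]/J$ is a quotient of $B$.

Let $N$ be $M\otimes_DE$ modulo its $D$-torsion submodule. This is a
finitely generated graded $B$-module. Form its \v Cech complex
$$\cC:\qquad 0\to\bigoplus_{\#\sigma=1}N_\sigma\to
\bigoplus_{\#\sigma=2}N_\sigma\to\cdots,$$
beginning in degree 0. It is a bounded complex of torsion-free $D$-modules.

We first compute $T(\cC)$. The \v Cech complex of $\F[z]/\mathfrak n$ is
homotopy equivalent, as a complex of vector spaces, to $\F^e$ in degree 0.
So after applying $T$, the \v Cech complex of $E$ is homotopy equivalent to
$T(D)^e$. The functors $\Tor_j^D(M,-)$ preserve torsion modules. Therefore
$M\otimes_D-$ preserves maps with torsion kernel and cokernel, and induces
an additive functor on the quotient category. It follows that $T(\cC)$ is
homotopy equivalent to $T(M)^e$. Thus
\begin{equation}\label{cech}
T(H^0\cC)\cong T(M^e),\qquad H^j\cC\mbox{ is torsion for }j>0.
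\end{equation}

Next we show that $\cC$ is FT. The algebra $B_\sigma$ is noetherian, by
Lemma \ref{charts}(i) and our assumption. So the Koszul homology
$$\Tor_i^S(N_\sigma,\C)=\Tor_i^S(N,\C)_\sigma$$
is finitely generated over $B_\sigma$. Being killed by $P$, it is finitely
generated over $C\otimes\C[z]_\sigma$, and in particular it is
hook-bounded. Evaluated on $V$, these modules form a coherent sheaf on a
projective space over the even part of $C(V)$. By Serre's finiteness
theorem its \v Cech cohomology is finitely generated over $C(V)$. Lemma
\ref{C} now shows that the \v Cech cohomology groups of $\Tor_i^S(N,\C)$
are finitely generated $C$-modules. They form the second page of a spectral
sequence converging to $\Tor^S_\bullet(\cC,\C)$, with finitely many terms
in each total degree. Hence $\cC$ is FT.

Let $j$ be largest with $H^j\cC\ne0$, and suppose that $j>0$. Then
$\Tor_0^S(H^j\cC,\C)=\Tor_{-j}^S(\cC,\C)$, so $H^j\cC$ is finitely
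generated. It is FT, by (\ref{cech}) and (\ref{hyp}). So the truncation of
$\cC$ which keeps the cohomology in degrees less than $j$ is FT. Repeating
this, we find that $H^0\cC$ is FT.

Finally, $H^0\cC$ is torsion-free. So the isomorphism in (\ref{cech}) is
represented by a map $M'\to H^0\cC$ with torsion kernel and cokernel, where
$M'\subseteq M^e$ and $M^e/M'$ is torsion. The cokernel and $M^e/M'$ are
finitely generated, hence FT. Then $M'$ is finitely generated by Lemma
\ref{FT}(iii), and FT by Lemma \ref{compare}. So $M^e$ is FT, and so is
$M$.
\end{proof}

\section{Noetherianity at Characteristic Zero}

\begin{theorem}\label{overC}
Every algebra $A$ of the form (\ref{A}) is noetherian.
\end{theorem}
\begin{proof}
Use induction on $r$; the case $r=0$ is Lemma \ref{C}. Suppose that some
finitely generated module $M$ is not FT. By Theorem \ref{points}(ii) we may
choose $M$ with $\fp=\rad\Ann M$ maximal.

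If $\fp$ is not prime, there are finitely generated ideals $I,J$, not
contained in $\fp$, with $IJ\subseteq\fp$. Then $I^kJ^kM=0$ for some $k$.
The modules $J^kM$ and $M/J^kM$ are finitely generated, and are killed by
$I^k$ and $J^k$ respectively. Both are FT by maximality, and so $M$ is FT.
This contradiction shows that $\fp$ is prime.

By maximality again, $D=A/\fp$ satisfies (\ref{hyp}). In studying
$D$-modules we may replace $C$ by $C/(\fp\cap C)$, which does not affect
the property FT. If $\fp$ then becomes 0, apply Proposition \ref{generic};
otherwise apply Proposition \ref{special}. In both cases all finitely
generated $D$-modules are FT.

In particular $D$ is FT, so $\fp$ is finitely generated, by Lemma
\ref{FT}(iii). Then $\fp^kM=0$ for some $k$, and each $\fp^jM/\fp^{j+1}M$
is a finitely generated $D$-module. So $M$ is FT, a contradiction.
\end{proof}

This brings us to our first main result.

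\begin{theorem}\label{zero}
Let $K$ be a field of characteristic 0. Every $GL$-algebra over $K$ which
is finitely generated in degrees at most 2 is noetherian.
\end{theorem}
\begin{proof}
It is enough to treat $\Sym(P')\otimes\Sym(P)$, where $P'$ and $P$ have
finite length, $P'$ has degrees at most 1, and $P$ has degree 2. The
algebra $\Sym(P')$ is hook-bounded, so for $K=\C$ we may apply Theorem
\ref{overC}.

In general, this algebra $A$ and the modules $F\otimes A$ are defined over
$\Q$. An infinite strictly ascending chain in $F\otimes A$ gives a sequence
of elements, none of which lies in the submodule generated by the earlier
ones. They are defined over a countable subfield of $K$, which embeds in
$\C$. Forming the submodule generated by given elements commutes with
extension of the field, so we would get such a chain over $\C$.
\end{proof}

\begin{cor}
Let $K$ have characteristic 0, let $P$ have finite length and degrees 1 and
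2, and let $M$ be a finitely generated $\Sym(P)$-module. For each $i$, the
degrees of the minimal $i$-th syzygies of $M(K^n)$ are bounded
independently of $n$.
\end{cor}
\begin{proof}
Each homology group of $\bigwedge^\bullet P\otimes M$ is finitely generated
and killed by $P$, so it has finite length. Now evaluate on $K^n$.
\end{proof}

\begin{example}
Fix $r$ and $k$. Consider the variety of $r$-tuples of complex $n\times n$
matrices for which some non-trivial linear combination has rank at most
$k$, or the variety for which every linear combination does. In each case
the full radical ideal, and each of its syzygy modules, is generated in
degrees bounded independently of $n$.
\end{example}

\section{Divided Powers and Non-zero Characteristic}

Now let $K$ be an infinite field of characteristic $p>0$. Let $L(\la)$ be
the irreducible polynomial representation of highest weight $\la$, and let
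$F^{[j]}$ be the $j$-th Frobenius twist of $F$. We use two facts from [J].
First, $L(\la)$ has a non-degenerate bilinear form with
$\langle gx,y\rangle=\langle x,g^ty\rangle$. Second, Steinberg's theorem
gives $L(\la)=\bigotimes_jL(\la^j)^{[j]}$, if $\la=\sum p^j\la^j$ and
consecutive parts of each $\la^j$ differ by less than $p$.

Call $P$ {\em large} if the set of all subsets of a countably infinite set,
ordered by inclusion, embeds in the ordered set of ideals of $\Sym(P)$. The
ascending chain condition then fails.

\begin{lemma}\label{reduce}
(i) If a subquotient of $P$ is large, so is $P$.
(ii) If $L(\la_2,\la_3,\ldots)$ is large, so is
$L(\la_1,\la_2,\la_3,\ldots)$.
\end{lemma}
\begin{proof}
(i) For quotients, take inverse images of ideals. If $P'\subseteq P$, then
$\Sym(P)$ is free over $\Sym(P')$, so extension of ideals is an embedding.

(ii) The ideals of $\Sym(K)$ satisfy the chain condition, so $\la_2>0$. Let
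$P=L(\la)$, and let $P'$ be the sum of the weight spaces whose first
coordinate has the largest possible value $\la_1$. For the copy of $GL$
acting on $e_2,e_3,\ldots$, the space $P'$ has $L(\la_2,\la_3,\ldots)$ as a
subquotient, so it is large. Let $\pi:\Sym(P)\to\Sym(P')$ be the
homomorphism which kills the other weight spaces of $P$.

Let $J$ be an ideal of $\Sym(P')$, and let $f\in J$. On a dense subset of
$GL(n,K)$ we can write $g=g_-g_0g_+$, where $g_0\in GL(1)\times GL(n-1)$,
and $g_+$ and $g_-$ are in the upper and lower block unipotent groups.
Consideration of the first coordinate of weights gives $g_+f=f$ and
$\pi(gf)=g_0f$. This lies in $J$, since $J$ is homogeneous. By density,
$\pi(gf)\in J$ for all $g$. So the $GL$-stable ideal generated by $J$ meets
$\Sym(P')$ in $J$.
\end{proof}

We next find a generic matrix inside each of the representations which
remain after removing rows.

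\begin{lemma}\label{matrix}
Let $Q=L(\la)$, where either $\la=(a)$ with $a>0$ not a power of $p$, or
$\la=(b,p^j)$. There is a polynomial map $x(v,v',u)$ from $\V^3$ to $Q$,
commuting with all linear maps of $\V$, with the following properties. It
is additive in $v$ and in $v'$, and homogeneous of some degrees $p^s,p^t,k$
in $v,v',u$. Both $x(e_1,e_2,e_1)$ and $x(e_2,e_1,e_1)$ are non-zero. One
of the following holds:
\begin{enumerate}
\item[(a)] $s\ne t$;
\item[(b)] $x$ is alternating in $v,v'$;
\item[(c)] $x$ is symmetric in $v,v'$, and $p$ is odd.
\end{enumerate}
\end{lemma}
\begin{proof}
We specify one or two factors of Steinberg's product. Every other factor is
a twist of a symmetric power, and in it we place the corresponding power of
$u$.

Let $\la=(a)$, with base $p$ digits $a_j$. If some $a_j\ge2$, then $p$ is
odd, and $(vv'u^{a_j-2})^{[j]}$ gives (c). Otherwise two digits $a_s,a_t$
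equal 1, and $v^{[s]}\otimes v'^{[t]}$ gives (a).

If $\la=(b,p^j)$, the $j$-th factor is the twist of $L(c+1,1)$ for some $c$
with $0\le c<p$. If $c=0$, use $v\wedge v'$. If $c>0$, let $h(u,v)$ be the
image of a highest weight vector of $L(c+1,1)$ under $e_1\mapsto u$,
$e_2\mapsto v$. It has degree $c+1$ in $u$, it is linear in $v$, and
$h(u,u)=0$. Let $x_0(v,v',u)$ be the coefficient of $\epsilon$ in
$h(u+\epsilon v,v')$. Then
$$x_0(u,v,u)=(c+1)h(u,v),\qquad x_0(v,u,u)=-h(u,v).$$
So the symmetrization and the antisymmetrization of $x_0$ take the values
$c\,h(e_1,e_2)$ and $(c+2)h(e_1,e_2)$ at $(e_1,e_2,e_1)$. Use the first if
$p$ is odd, and the second if $p=2$.
\end{proof}

Fix such $Q$ and $x$, and put $X(i,j)=x(e_i,e_j,e_1)$. For $i\ne j$ this
is non-zero, since a linear map of $\V$ sends it to $x(e_1,e_2,e_1)$ or
$x(e_2,e_1,e_1)$. In case (c) we also have $X(i,i)\ne0$ for $i>1$; for
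otherwise $x(v,v,e_1)=0$ for all $v$, and so $2X(1,2)=0$. Apart from the
relation $X(j,i)=\pm X(i,j)$ in cases (b) and (c), the $X(i,j)$ have
distinct weights. So we may take the non-zero ones to be part of a basis
$\{X_\alpha\}$ of $Q$ consisting of weight vectors.

Let $\cD$ be the divided power algebra of $Q$ [R]. It is obtained by base
change to $K$ from the $\Z$-span of the monomials
$\prod X_\alpha^{a_\alpha}/a_\alpha!$. On elements of positive degree it
has an operation $\gamma$, commuting with $GL$, which over $\Z$ is
$\gamma(f)=f^p/p!$. For any derivation $\partial=\partial/\partial
X_\alpha$,
\begin{equation}\label{gamma}
f^p=0,\qquad\partial\gamma(f)=\frac{f^{p-1}\,\partial f}{(p-1)!}.
\end{equation}
The form on $Q$ gives a pairing of $\Sym(Q)$ with $\cD$. It is perfect on
each weight space, these being finite-dimensional, and multiplication by an
element of $Q$ is adjoint to a linear combination of the derivations
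$\partial$. So taking annihilators embeds the $GL$-stable subspaces of
$\cD$ which are closed under these derivations in the set of ideals of
$\Sym(Q)$, reversing the order.

In cases (a) and (c), let $\cU_n\subseteq\cD$ be the span of all
determinants
$$\det\bigl(x(v_i,v'_j,u)\bigr)_{1\le i,j\le n},\qquad v_i,v'_j,u\in\V,$$
and let $f_n=\det(X(i,j))_{1\le i,j\le n}$. In case (b) use the Pfaffians
of the $2n\times2n$ matrices $(x(v_i,v_j,u))$ and $(X(i,j))$ instead. Let
$\cU=\bigoplus_{n\ge0}\cU_n$, where $\cU_0=K$. This space is $GL$-stable,
and by Laplace expansion it is closed under the derivations. The same is
then true of the span $\cM$ of all products of $p$ elements of $\cU$. Thus
$\cM$ is spanned by the bideterminants, or their Pfaffian analogues, having
at most $p$ columns.

\begin{example}
Let $p=2$ and $Q=\bigwedge^2\V$, and write $ij$ for $X(i,j)$. Then
$f_2=12\cdot34-13\cdot24+14\cdot23$. We have $f_2^2=0$ in $\cD$, but
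$$\gamma(f_2)=12\cdot24\cdot34\cdot13+12\cdot23\cdot34\cdot14
+13\cdot23\cdot24\cdot14.$$
This is the sum of the three 4-cycles on four vertices.
\end{example}

\begin{lemma}\label{outside}
If $n\ge5$, then $\gamma(f_n)\notin\cM$.
\end{lemma}
\begin{proof}
We first show that $\cM$ has no non-zero vector of the weight of
$\gamma(f_n)$. Put $N=n$ and $w=p^s+p^t$ in cases (a) and (c), and put
$N=2n$ and $w=p^s$ in case (b). With $\varepsilon_i$ the weight of $e_i$,
the weight in question is
\begin{equation}\label{weight}
pkn\,\varepsilon_1+pw(\varepsilon_1+\cdots+\varepsilon_N).
\end{equation}
In spanning $\cU_m$ we may take the $v_i$ to be distinct basis vectors, and
likewise the $v'_j$. We may then pass to the coefficient of a monomial in
the coordinates of $u$. This gives a vector of weight $\omega+\omega'$.
Here $\omega$ comes from the $v_i$ and $v'_j$, and has entries between 0
and $w$, while $\omega'$ comes from $u$, and has non-negative entries with
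sum $km$.

Suppose that a product of $p$ such vectors has weight (\ref{weight}). Their
sizes $m$ add up to $pn$. The first coordinate of (\ref{weight}) is then as
large as it can be, which forces $\omega'=km\,\varepsilon_1$ in each
factor. Consequently each $\omega$ is
$w(\varepsilon_1+\cdots+\varepsilon_N)$. So each factor is $\pm f_n$, and
the product is 0 by (\ref{gamma}).

It remains to show that $\gamma(f_n)\ne0$. Regard $f_n$ as a polynomial
over $\Z$. It is enough to find a monomial, with all exponents less than
$p$, whose coefficient in $f_n^p/p!$ is a unit at $p$.

In case (a) let $m_1=\prod X(i,i+1)$ and $m_2=\prod X(i,i+2)$, with indices
modulo $n$. In case (b) let $m_1$ and $m_2$ correspond to the two perfect
matchings in the cycle $1,2,\ldots,2n$. In both cases $m_1$ and $m_2$ are
square-free and coprime, and they are the only terms of $f_n$ which divide
$m_1^{p-1}m_2$. The coefficient of $m_1^{p-1}m_2$ is therefore
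$\pm1/(p-1)!$.

In case (c) put $a=n-1$, $b=n$, $h=(p-1)/2$ and
$\Delta=\prod_{i=2}^{n-2}X(i,i)$. Let
\begin{align*}
m_0&=X(1,2)X(2,3)\cdots X(n-3,n-2)X(n-2,1)\,X(a,a)X(b,b),\\
m_1&=\Delta\,X(1,a)^2X(b,b),\\
m_2&=\Delta\,X(1,b)^2X(a,a).
\end{align*}
The monomial $m_0m_1^hm_2^h$ has all exponents less than $p$. It does not
involve $X(1,1)$, and each edge of the cycle $1,\ldots,n-2$ occurs in it
just once. So the only terms of $f_n$ dividing it are $m_0$, $m_1$ and
$m_2$, whose coefficients are $\pm2$, $-1$ and $-1$. Its expression as a
product of these is unique, and its coefficient is $\pm2/(h!)^2$.
\end{proof}

Our second main result follows.

\begin{theorem}\label{charp}
Let $K$ be an infinite field of characteristic $p>0$, and let $P$ be a
polynomial representation of finite length. If each composition factor of
$P$ is $K$ or $\V^{[j]}$ for some $j\ge0$, then the $GL$-stable ideals of
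$\Sym(P)$ satisfy the ascending chain condition. Otherwise $P$ is large,
and $\Sym(P)$ is not noetherian.
\end{theorem}
\begin{proof}
In the first case each weight of $P$ is 0 or $p^j\varepsilon_i$. So $P$ has
a basis consisting of finitely many invariants and finitely many sequences
$x_1,x_2,\ldots$, on which permutation matrices act through the subscripts.
By Cohen's theorem [Co], the ideals of such a polynomial ring which are
stable under permutations satisfy the ascending chain condition.

Otherwise $P$ has a composition factor $L(\la)$ with $\la$ neither empty
nor of the form $(p^j)$. If the last part of $\la$ is not a power of $p$,
delete all the other parts. If it is a power of $p$, delete all but the
last two. By Lemma \ref{reduce}, it is enough to show that each $Q$ of
Lemma \ref{matrix} is large.

For a set $E$ of integers $n\ge5$, let $\cM_E$ be spanned by $\cM$ and the
elements $\gamma(f)$ with $f\in\cU_n$ and $n\in E$. This space is
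$GL$-stable. By (\ref{gamma}) the derivations map it into $\cM$, so its
annihilator is an ideal of $\Sym(Q)$. The elements of $\gamma(\cU_n)$ have
degree $pn$ in $\cD$. Lemma \ref{outside} therefore shows that
$\gamma(f_n)\in\cM_E$ if and only if $n\in E$. Hence
$\cM_E\subseteq\cM_{E'}$ if and only if $E\subseteq E'$, and $Q$ is large.
\end{proof}

\begin{cor}
Let $K$ be an infinite field, and let $P$ be a non-zero finite direct sum
of copies of $\Sym^2\V$, $\bigwedge^2\V$ and $\V\otimes\V$. Then $\Sym(P)$
is noetherian if and only if $K$ has characteristic 0.
\end{cor}
\begin{proof}
The weight $\varepsilon_1+\varepsilon_2$ occurs in $P$, but not in $K$ or
in any $\V^{[j]}$. Apply Theorems \ref{zero} and \ref{charp}.
\end{proof}

\begin{thebibliography}{CEFN}

\bibitem[BR]{BR} A.~Berele and A.~Regev, Hook Young diagrams with
applications to combinatorics and to representations of Lie superalgebras,
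Adv. Math. 64 (1987).

\bibitem[CEFN]{CEFN} T.~Church, J.~Ellenberg, B.~Farb and R.~Nagpal,
FI-modules over Noetherian rings, Geom. Topol. 18 (2014).

\bibitem[Cl]{Cl} G.~Cliff, A basis of bideterminants for the coordinate
ring of the orthogonal group, Comm. Algebra 36 (2008).

\bibitem[Co]{Co} D.~E.~Cohen, Closure relations, Buchberger's algorithm,
and polynomials in infinitely many variables, in Computation Theory and
Logic, Lecture Notes in Comput. Sci. 270, Springer, 1987.

\bibitem[DEP]{DEP} C.~De Concini, D.~Eisenbud and C.~Procesi, Young
diagrams and determinantal varieties, Invent. Math. 56 (1980).

\bibitem[Dr]{Dr} J.~Draisma, Topological Noetherianity of polynomial
functors, J. Amer. Math. Soc. 32 (2019).

\bibitem[E]{E} R.~H.~Eggermont, Finiteness properties of congruence classes
of infinite-by-infinite matrices, Linear Algebra Appl. 484 (2015).

\bibitem[Gab]{Gab} P.~Gabriel, Des cat\'egories ab\'eliennes, Bull. Soc.
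Math. France 90 (1962).

\bibitem[Gan]{Gan} K.~Ganapathy, Non-noetherian GL-algebras in
characteristic two, preprint, 2024.

\bibitem[J]{J} J.~C.~Jantzen, Representations of Algebraic Groups, 2nd ed.,
Amer. Math. Soc., 2003.

\bibitem[NSS]{NSS} R.~Nagpal, S.~Sam and A.~Snowden, Noetherianity of some
degree two twisted commutative algebras, Selecta Math. 22 (2016).

\bibitem[R]{R} N.~Roby, Les alg\`ebres \`a puissances divis\'ees, Bull.
Sci. Math. 89 (1965).

\bibitem[SS]{SS} S.~Sam and A.~Snowden, Sp-equivariant modules over
polynomial rings in infinitely many variables, Trans. Amer. Math. Soc. 375
(2022).

\bibitem[S1]{S1} A.~Snowden, Syzygies of Segre embeddings and
$\Delta$-modules, Duke Math. J. 162 (2013).

\bibitem[S2]{S2} A.~Snowden, The spectrum of a twisted commutative algebra,
Proc. Lond. Math. Soc. 128 (2024).

\end{thebibliography}

\end{document}
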